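# Computational Optimal Transport: Polylogarithmic Depth at the Price of Matrix Multiplication

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the parallel complexity of approximating the optimal transport (OT) distance between two discrete distributions of size $n$, up to accuracy $\varepsilon$. For every fixed $\delta>0$, we give a randomized algorithm that performs $\widetilde O(n^{\omega+\delta})$ arithmetic operations in depth $\widetilde O(1)$. Here $\omega\le 9/4$ is the exponent of matrix multiplication, and $\widetilde O$ hides powers of $\log(n/\varepsilon)$. Sinkhorn's algorithm and its accelerated successors have depth polynomial in $1/\varepsilon$, and interior point methods have depth $\widetilde O(\sqrt n)$. To our knowledge, no earlier algorithm reached polylogarithmic depth with even $O(n^3)$ operations. For integer data our algorithm is exact. In particular, it solves the assignment problem within a factor $n^\delta$ of the best polylogarithmic-depth bound for unweighted bipartite matching.

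## 1. Introduction

OT distances are a standard tool for comparing histograms and point clouds. They owe much of their popularity to Sinkhorn's algorithm (Cuturi, 2013), whose iterations are matrix-vector products and run well on parallel hardware. Two quantities therefore measure the cost of an OT algorithm. Its *work* is the total number of operations, and its *depth* is the length of the longest chain of dependent operations.

Given a cost matrix $C\in[0,1]^{n\times n}$ and probability vectors $r,c\in\mathbb R^n$, the *OT problem* is
$$\min_{X\in\mathcal U(r,c)}\langle C,X\rangle,\qquad \mathcal U(r,c):=\{X\in\mathbb R_+^{n\times n}:X\mathbf 1=r,\ X^T\mathbf 1=c\}.\tag{1}$$
For $\varepsilon\in(0,1/2]$, we look for a plan $\widehat X\in\mathcal U(r,c)$ with
$$\langle C,\widehat X\rangle\le\min_{X\in\mathcal U(r,c)}\langle C,X\rangle+\varepsilon.\tag{2}$$
All known algorithms of moderate work pay for high accuracy with a polynomially long sequence of iterations. Our goal is to show that this is unnecessary.

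**Related work.** Improving on Altschuler et al. (2017), Dvurechensky et al. (2018) showed that $\widetilde O(1/\varepsilon^2)$ Sinkhorn iterations give (2). They also showed that accelerated gradient descent lowers the dependence on accuracy to $1/\varepsilon$, at the cost of a higher power of $n$ (see also Lin et al., 2019). Jambulapati et al. (2019) removed this cost. Sequentially, (1) can now be solved to high accuracy in nearly linear time (van den Brand et al., 2021; Chen et al., 2022). The parallel version of the first of these methods has depth $\widetilde O(\sqrt n)$ (van den Brand et al., 2025).

Polylogarithmic depth is known only through algebra. Perfect matchings can be found in this depth (Karp et al., 1986; Mulmuley et al., 1987), and $\widetilde O(n^\omega)$ work suffices (Sankowski, 2008). Costs and masses are the obstacle, because algebraic methods encode them in unary. With integer costs up to $W$ and integer marginals of total mass $U$, these methods take $\widetilde O(WU^\omega)$ operations (Sankowski, 2009; Gabow & Sankowski, 2013). Scaling makes the dependence on $W$ and $U$ logarithmic, but leaves subproblems with numbers of order at least $n$. This gives the large work bound of Orlin & Stein (1993).

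*Table 1.* Algorithms for (2), up to polylogarithmic factors. The fourth row is the bound for minimum-cost flow with $m$ arcs, as recorded by van den Brand et al. (2025).

| Algorithm | Work | Depth |
|---|---|---|
| Sinkhorn (Dvurechensky et al., 2018) | $n^2/\varepsilon^2$ | $1/\varepsilon^2$ |
| (Jambulapati et al., 2019) | $n^2/\varepsilon$ | $1/\varepsilon$ |
| (van den Brand et al., 2025) | $n^2$ | $\sqrt n$ |
| (Orlin & Stein, 1993) | $m^{\omega+4}$ | $1$ |
| This paper (Alg. 2) | $n^{\omega+\delta}$ | $1$ |

**Our contributions** are the following.

- An algorithm for (2) with arbitrary marginals, $\widetilde O(n^{\omega+\delta})$ work and $\widetilde O(1)$ depth (Theorem 3). It is exact for integer data (Corollary 1).
- An algorithm that finds a plan with given marginals and given admissible pairs in $\widetilde O(n^\omega)$ work and $\widetilde O(1)$ depth (Theorem 1).
- An analogue of repeated squaring for flows along short paths in directed networks (Theorem 2).

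The main idea is as follows. Lengths can be enforced by expanding a network in time (Ford & Fulkerson, 1958), but $K$ time steps multiply its size by $K$. Random sampling divides the number of vertices that need to be remembered by about $K$ (Ullman & Yannakakis, 1991). We alternate the two operations, so that every level of the resulting hierarchy is described by matrices of order about $n$. The flow in the hierarchy is too large to write down. We sample it instead, and use the samples to shrink the capacities until *every* feasible flow is cheap.

We borrow several other tools: matrix representations of linkings (Edmonds, 1967; Schrijver, 1979), the isolation argument (Mulmuley et al., 1987), geometric length classes (Zwick, 2002), Euler partitions (Gabow, 1976; Cohen, 1995), and primal-dual scaling (Gabow & Tarjan, 1989).

**Notation.** We write $\|X\|_1$ for the sum of the absolute values of the entries of $X$, and $X_+$ for its entrywise positive part. The exponent $\omega$ is taken over $\mathbb Q$. It satisfies $\omega\le 9/4$ (OpenAI, 2026; Pass, 2026), and the slack $\delta$ lets us treat it as attained.

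In Sections 2 and 3, $N$ is a size parameter and $\widetilde O$ hides powers of $\log N$, whose exponents may depend on $\delta$. "With high probability" (w.h.p.) means with probability $1-N^{-k}$ for any prescribed constant $k$. Linear algebra is over a prime field $\mathbb F$ whose size is a sufficiently large power of $N$. By the Schwartz–Zippel lemma, a nonzero polynomial of degree $N^{O(1)}$ is then w.h.p. nonzero at a random point. All other numbers we compute have $\widetilde O(1)$ more bits than the input.

We use three known facts. Each algorithm below has depth $\widetilde O(1)$ and succeeds w.h.p.

- **(F1)** The inverse and a basis of the kernel of an $m\times m$ matrix over $\mathbb F$ can be computed in $\widetilde O(m^\omega)$ work (Kaltofen & Pan, 1991; 1992).
- **(F2)** Exact distances from a source in an $n$-vertex digraph with nonnegative integer lengths at most $n^{O(1)}$ can be computed in $\widetilde O(n^\omega)$ work. Indeed, Rozhoň et al. (2023) reduce this problem to $\widetilde O(1)$ computations of $(1+O(1/\log n))$-approximate distances. Zwick (2002) obtains those from $\widetilde O(1)$ products of matrices with $\widetilde O(1)$-bit entries.
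- **(F3)** Prefix sums, spanning forests, subtree sums and Euler orientations take nearly linear work (JáJá, 1992).

## 2. Nested Networks

In this section, we show how to access a flow in a large network assembled from copies of a few small pieces. We then apply this to the OT problem without costs.

### 2.1. Gadgets and Their Compression

We begin with a search procedure in the spirit of Karp et al. (1986) and Sankowski (2008).

**Lemma 1.** *Let $P,Q\in\mathbb F^{m\times m}$ with $m\le N^{O(1)}$. Call $Z\subseteq\{1,\dots,m\}$ good if the matrix with columns $Q_e$ for $e\in Z$ and $P_e$ for $e\notin Z$ is nonsingular. If a good set exists, one can be found w.h.p. in $\widetilde O(m^\omega)$ work and $\widetilde O(1)$ depth.*

*Proof.* We decide the indices in rounds. Once an index is decided, both of its columns are overwritten by the chosen one. In each round, draw independent uniform weights $w_e\in\{0,1\}$. Call $e$ *ambiguous* if it lies in some, but not all, good sets of minimum weight. With the other weights fixed, at most one value of $w_e$ makes $e$ ambiguous. We decide every undecided index that is not ambiguous, in the way that all good sets of minimum weight do. A good set survives, and the expected number of undecided indices is at least halved. Hence $O(\log N)$ rounds suffice.

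It remains to classify the indices. Let $G(x)$ have columns $P_e+z_ex^{w_e}Q_e$. Then
$$\det G(x)=\sum_{Z\text{ good}}d_Z\,x^{w(Z)}\prod_{e\in Z}z_e,\qquad d_Z\ne0.$$
Let $\varphi(z)$ be the coefficient of the lowest power of $x$, and write $\varphi=\varphi_e^0+z_e\varphi_e^1$ with $\varphi_e^0,\varphi_e^1$ independent of $z_e$. Choose $z$ at random. W.h.p. every nonzero polynomial among $\varphi$, $\varphi_e^0$, $z_e\varphi_e^1$ and $\det G(1)$ takes a nonzero value. By Cramer's rule, $(G(x)^{-1}P)_{ee}$ is regular at $x=0$, with value $\varphi_e^0/\varphi$. This value is $0$ exactly when $e$ lies in all good sets of minimum weight, and $1$ exactly when it lies in none.

So we only need the constant term of the Laurent series of $G(x)^{-1}$. With $E=G(1)^{-1}G(0)$, we have $G(x)=G(1)(E+x(I-E))$. Split $\mathbb F^m=\operatorname{im}E^m\oplus\ker E^m$. On the first summand $E$ is invertible, and $(E+x(I-E))^{-1}$ has constant term $E^{-1}$. On the second summand $E$ is nilpotent, and the series contains only negative powers of $x$. Repeated squaring and (F1) compute the splitting and the inverse. □

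A *gadget* is a matrix over $\mathbb F$ whose columns, called *ports*, are labelled as inputs or outputs. A set $S$ of ports is a *state* if the inputs outside $S$, together with the outputs in $S$, form a square nonsingular submatrix. The ports in $S$ are called *active*. We use two basic kinds of gadgets.

- A *switch of surplus $\sigma$* is a Vandermonde matrix whose number of rows is $\sigma$ plus the number of inputs. Its states are all sets with $\sigma$ more active outputs than active inputs.
- The *edge gadget* of a bipartite graph between inputs and outputs is $[\,I\mid M\,]$. The matrix $M$ has independent random entries on the edges and zeros elsewhere. In every state, the active inputs can be perfectly matched to the active outputs. Conversely, any fixed set that can be so matched is w.h.p. a state.

An *assembly* consists of gadgets and *wires*. Each wire joins an output to an input, and each port lies on at most one wire. Ports on no wire are *external*. A *configuration* is a choice of a state for each gadget such that the two ends of every wire are both active or both inactive.

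**Lemma 2.** *Consider an assembly with $m\le N^{O(1)}$ ports that has a configuration. In $\widetilde O(m^\omega)$ work and $\widetilde O(1)$ depth we can compute a random gadget on its external ports, called its compression, with the following properties.*

*(a) The active external ports of any fixed configuration form w.h.p. a state of the compression.*

*(b) Every state of the compression extends to a configuration, which can be found w.h.p. within the same bounds.*

*Proof.* Place the gadgets in a block diagonal matrix. For each wire $e$, let $P_e$ and $Q_e$ be the columns of its two ends. Let $W$ have columns $P_e+z_eQ_e$ with random $z_e$, and let $B$ consist of the external columns. For a set $S$ of external ports, let $B_S$ consist of the inputs outside $S$ and the outputs in $S$.

If $[W\mid B_S]$ is square, expand its determinant by multilinearity. There is one term for each choice of one end of every wire, and different choices give different monomials in $z$. Declare an output active if it is chosen, and an input active if it is not. Then the nonzero terms are exactly the configurations extending $S$.

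If $W$ has dependent columns, return a gadget without states. Otherwise return $YB$, where the rows of $Y$ form a basis of the left kernel of $W$. In both cases, $S$ is a state exactly when $[W\mid B_S]$ is square and nonsingular. This gives (a), and Lemma 1 gives (b). □

### 2.2. Sampling from a Tower

A *tower* of height $A$ and degree $b$ has *members* at levels $0,\dots,A$. The members of level $0$ are edge gadgets. A member of level $a\ge1$ is an assembly of switches and exactly $b$ *children*. Each child stands for a member of level $a-1$ and has that member's external ports. Level $A$ has a single member, the *root*. The *size* of the tower is the total number of ports, with each member counted once.

Substituting members for children recursively gives the *unfolded network*, a $b$-ary tree with $b^{A-a}$ nodes at level $a$. A *routing* marks ports of the unfolded network as active so that:

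- the two ends of each wire agree;
- each switch has its prescribed surplus;
- the active ports of each edge gadget can be perfectly matched along its edges.

**Lemma 3.** *Let a tower have size $m\le N^{O(1)}$, with $A=\widetilde O(1)$ and $b^A\le N^{O(1)}$. Suppose some routing has a given set $S$ as the active external ports of the root. Then w.h.p. we can implicitly fix one such routing, so that its restriction to any root-to-leaf branch can be computed on request. The preprocessing and each request take $\widetilde O(m^\omega)$ work and $\widetilde O(1)$ depth.*

*Proof.* For the analysis, fix a routing in advance. Draw the edge gadgets and compress the members level by level, replacing each child by the gadget already computed for it. Apply Lemma 2(a) inductively, with a union bound over the $N^{O(1)}$ nodes. W.h.p. the active external ports of every node form a state of its gadget. In particular, $S$ is a state at the root.

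Now draw one random string for each level. Starting from $S$, Lemma 2(b) extends the state of a node to states of its switches and children. Use the string of a level in all calls at that level. The inputs of these calls depend only on the strings of higher levels, so w.h.p. all calls succeed. Together they define a routing. A branch requires only $A$ of the calls. □

### 2.3. Complexity of Finding a Feasible Plan

**Theorem 1.** *Let a bipartite graph have $N$ rows and $N$ columns, with nonnegative integer masses at most $N^{O(1)}$. Suppose that some nonnegative matrix supported on its edges has these masses as marginals. Then an integer such matrix can be found w.h.p. in $\widetilde O(N^\omega)$ work and $\widetilde O(1)$ depth.*

*Proof.* An integer plan exists by total unimodularity. Split the columns into halves $J_1,J_2$. We first find the amounts that the rows send to $J_1$ in some integer plan. We keep integer intervals $[z_i^-,z_i^+]$, initially $[0,r_i]$, that contain these amounts for some integer plan. Here $r_i$ is the mass of row $i$.

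Replace row $i$ by three rows. One has mass $z_i^-$ and may use only $J_1$. One has mass $r_i-z_i^+$ and may use only $J_2$. The third is *flexible*: it has mass $z_i^+-z_i^-$ and may use both halves. Break each row and column into *items* whose masses are distinct powers of two, all below $2^A$ with $A=O(\log N)$.

We build a tower of degree $2$ with one member per level. The edge gadget has an output for each column item. It has an input $(\iota,k)$ for each row item $\iota$ and each half $J_k$ that $\iota$ may use. This input is joined to the items of those columns in $J_k$ that are adjacent to the row of $\iota$.

Level $a\ge1$ *owns* the items of mass $2^{A-a}$ and has external ports for all lighter items. Each external port is connected to the corresponding ports of both children through a switch of surplus $0$. An owned row item is a switch of surplus $1$, without inputs, that feeds its inputs in both children. An owned column item is a switch of surplus $-1$, without outputs, that is fed by its outputs in both children.

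Level $a$ has $2^{A-a}$ nodes, so the matchings at the leaves of any routing add up to an integer plan on the items. Conversely, view an integer plan on the items as a bipartite multigraph. An Euler partition splits its edges into two parts, in which the degrees of each vertex differ by at most one. Give one part to each child and continue. At a node of level $a$, every owned item has degree exactly one and every lighter item has degree at most one. Hence the plan defines a routing.

Apply Lemma 3. A flexible item owned by level $a$ sends to $J_1$ one unit for each level-$a$ node at which its switch chooses $k=1$. A uniformly random branch visits a uniformly random node of each level. By Hoeffding's inequality, $O(\log N)$ branches estimate the fraction sent to $J_1$ within $1/8$, for all flexible items simultaneously. Thus we can shrink every interval by a factor of four. After $O(\log N)$ rounds, all intervals are points.

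The problem has now split into two feasible problems. Splitting the rows of both in the same way gives four feasible problems of half the size, and we recurse on them in parallel. A problem with $k$ rows and $k$ columns needs towers of size $\widetilde O(k)$. Since $\omega\ge2$, the total work is $\sum_i4^i\,\widetilde O((N/2^i)^\omega)=\widetilde O(N^\omega)$. □

## 3. Flows along Short Paths

In this section, we bring in the costs. We find a polylogarithmic fraction of the largest flow that can be sent along paths of a given length.

### 3.1. General Problem and Algorithm

A *network* is a digraph on $N$ vertices, with a source $s$ that has no incoming arcs and a sink $t$ that has no outgoing arcs. Every other vertex has a capacity $u_v\in[0,\infty]$ and a length $\ell_v\ge0$, and $\ell_s=\ell_t=0$. Arcs have no capacities or lengths. A flow has throughputs $x_v\le u_v$ and cost $\sum_v\ell_vx_v$. The length of a walk is the total length of its vertices other than the first. For $F,L>0$, the network *carries $(F,L)$* if it has a flow of value $F$ made of $s$–$t$ paths of length at most $L$.

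Fix $\delta\in(0,1)$, and let $\gamma\le1/2$ satisfy $1/\gamma=\widetilde O(1)$. Put $K=\lceil N^{\delta/12}\rceil$, and let $A=O(1/\delta)$ be the least integer with $K^{A-1}\ge2N$. Put $\theta=\gamma/(20A^2)$ and $\eta=\theta/(2K\kappa_0)$. The quantities $q_v$, $y_v$ and $\kappa_0=\widetilde O(1)$ are defined in Section 3.2.

---

**Algorithm 1** Short Flow

**Input:** A network and parameters $F,L,\gamma$.

1. Delete the vertices with $\ell_v>L$, and cap all capacities at $F$.
2. **Repeat** steps 3–5 $A$ times:
3. &emsp;Build the tower of Section 3.2 for the current $u,F,L$.
4. &emsp;From $\widetilde O(\eta^{-2})$ random branches, compute estimates $\hat y_v$ of $y_v$.
5. &emsp;Set $u_v=F\min\{q_v,\hat y_v+\eta q_v\}$, then $F=F/\kappa_0$ and $L=(1+3\theta)^AL$.
6. Round the capacities and find a flow by Theorem 1, ignoring the lengths.

**Output:** The flow if it has the properties in Theorem 2, and "fail" otherwise.

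---

**Theorem 2.** *Algorithm 1 takes $\widetilde O(N^{\omega+\delta})$ work and $\widetilde O(1)$ depth. There is $\kappa=\widetilde O(1)$ such that, if the network carries $(F,L)$, the algorithm w.h.p. returns a flow of value $F^*\ge F/\kappa$ and cost at most $(1+\gamma)LF^*$. The arc values are multiples of a power of two $\nu\ge F/N^{O(1)}$, and are at most $N^{O(1)}\nu$.*

The proof is given in Section 3.3, after the analysis of the tower.

### 3.2. A Tower of Time-Expanded Networks

Let $q_v=\min\{u_v/F,1\}$ and $q_s=q_t=1$. Delete the vertices with $q_v<1/(2N)$. Draw independent uniform $\xi_v\in[0,1]$ and define nested sets of *terminals*
$$V_a=\{s,t\}\cup\{v:\xi_vq_vK^{a-1}\le1\}\quad(0\le a<A),\qquad V_A=\{s,t\}.$$
The set $V_0$ contains all vertices. Let $\beta=\Theta(\log N)$ be a sufficiently large integer. Every member of level $a$ will have $p_a(v)=\beta\lceil q_vK^a\rceil$ inputs, and as many outputs, for each $v\in V_a$.

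If $v\in V_a\setminus V_{a+1}$, then $q_vK^a\ge1$. For $a+1<A$ this follows from $\xi_v\le1$, and for $a+1=A$ it follows from $K^{A-1}\ge2N$. Therefore
$$p_a(v)\le2\beta q_vK^a\qquad\text{for }v\in V_a\setminus V_{a+1}.\tag{3}$$
Moreover, $\Pr[v\in V_a]\cdot\lceil q_vK^a\rceil\le2K$ for $v\ne s,t$, and each $\lceil q_vK^a\rceil$ is at most $K^A\le2NK^2$. By the Chernoff bound, w.h.p.
$$\sum_{v\in V_a}p_a(v)=\widetilde O(NK^2)\qquad\text{for all }a.\tag{4}$$
We stop with "fail" if (4) is violated.

Next, put
$$h=\beta K,\quad H=\lceil h/\theta\rceil,\quad T=\lfloor(1+3\theta)H\rfloor,\quad g=\lceil\log_{1+\theta}H\rceil,$$
and define *delays* $d_j=\lceil H(1+\theta)^{-j}\rceil$ for $0\le j\le g$. Note that $d_g=1$.

The members of level $a$ are denoted by $\mathcal N_a(\lambda)$, where $\lambda=L(1+\theta)^{-k}$ and $0\le k\le(A-a)g$. The root is $\mathcal N_A(L)$. The edge gadget $\mathcal N_0(\lambda)$ joins the inputs of $v$ to the outputs of $w$ whenever $(v,w)$ is an arc and $\ell_w\le\lambda$.

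The assembly $\mathcal N_{a+1}(\lambda)$ has one child $\mathcal N_a(\lambda(1+\theta)^{-j})$ for each pair of integers $\tau\ge0$ and $0\le j\le g$ with $\tau+d_j\le T$. This child *starts* at time $\tau$ and *ends* at time $\tau+d_j$. The assembly has the following switches, all of surplus $0$.

- For each $v\in V_a\setminus V_{a+1}$ and each time $\tau$, one switch is fed by the $v$-outputs of the children ending at $\tau$. It feeds the $v$-inputs of the children starting at $\tau$.
- For each $v\in V_{a+1}$, one switch has the $p_{a+1}(v)$ external $v$-inputs and feeds the $v$-inputs of all children. Another is fed by the $v$-outputs of all children and has the external $v$-outputs.

The degree $b$ is the same for all members, and $K\le b\le T(g+1)=\widetilde O(K)$. By (4), the tower has size $\widetilde O(NK^3)$. Set $\kappa_0=2\beta(b/K)^A$, which is $\widetilde O(1)$ because $A$ is constant. We consider only routings in which the active ports of the root are $K^A$ fixed inputs of $s$ and $K^A$ fixed outputs of $t$.

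The first lemma turns a routing into a flow in the original network.

**Lemma 4.** *Every routing defines $K^A$ walks from $s$ to $t$, each of length at most $(1+3\theta)^AL$. For $v\in V_a\setminus V_{a+1}$, let $y_v$ be the total number of their visits to $v$, divided by $\kappa_0K^A$. Then $y_v$ is the mean of a random variable with values in $[0,q_v]$ that can be read off a uniformly random branch.*

*Proof.* Pair the active inputs with the active outputs in every switch and, along edges, in every edge gadget. The unfolded network is acyclic, so this splits the routing into $K^A$ trajectories. Each of them traces an $s$–$t$ walk.

Inside a node $\mathcal N_{a+1}(\lambda)$, a trajectory passes through children whose delays sum to at most $T$. Since $\lambda(1+\theta)^{-j}\le\lambda d_j/H$, the parameters of these children sum to at most $(1+3\theta)\lambda$. By induction, a passage through $\mathcal N_a(\lambda)$ traces a walk of length at most $(1+3\theta)^a\lambda$.

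A visit to $v\in V_a\setminus V_{a+1}$ takes place at a switch of the first kind at level $a+1$. So the visits correspond to the active $v$-inputs of the $b^{A-a}$ nodes of level $a$. Count these inputs in a uniformly random such node, and multiply the count by $b^{A-a}/(\kappa_0K^A)$. The result has mean $y_v$, and it is at most $q_v$ by (3). □

The second lemma goes in the opposite direction.

**Lemma 5.** *If the network carries $(F,L)$, then w.h.p. over $\xi$ a routing exists.*

*Proof.* Divide the given flow by $F$ to get a distribution on paths $P$ with $\Pr[v\in P]\le q_v$. The mean of $\sum_{v\in P}1/q_v$ is at most $N$. Condition on this sum being at most $2N$, an event of probability at least $1/2$. We obtain a distribution on paths of length at most $L$ with
$$\sum_{v\in P}1/q_v\le2N,\qquad\Pr[v\in P]\le2q_v.\tag{5}$$
These paths avoid the deleted vertices. For each label $\sigma\in\{0,\dots,K-1\}^A$, draw an independent path $P_\sigma$ from this distribution. The vertices of $V_a$ cut a path into *$a$-segments*.

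We claim that w.h.p. every $(a+1)$-segment of every $P_\sigma$ consists of at most $h$ $a$-segments. If $a+1<A$, then given $V_a$, each of its vertices stays in $V_{a+1}$ independently with probability at least $1/K$. So $h$ consecutive ones on a given path are all dropped with probability at most $Ne^{-\beta}$. If $a+1=A$, then by (5) the expected number of inner vertices of the path that lie in $V_{A-1}$ is at most $2NK^{2-A}\le K$. The Chernoff bound gives the claim.

We now assign segments to nodes, starting by assigning each whole path to the root. Suppose that an $(a+1)$-segment of $P_\sigma$ of length at most $\lambda$ is assigned to a node $\mathcal N_{a+1}(\lambda)$. Let its $a$-segments have lengths $\lambda_1,\dots,\lambda_k$, where $k\le h$. Let $j_i$ be the largest $j\le g$ with $\lambda_i\le\lambda(1+\theta)^{-j}$. Then $d_{j_i}\le(1+\theta)H\lambda_i/\lambda+1$, so
$$\sum_id_{j_i}\le(1+\theta)H+h\le(1+2\theta)H.$$
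Assign the $i$-th $a$-segment to the child with index $j_i$ that starts at time $\sigma_{a+1}+d_{j_1}+\dots+d_{j_{i-1}}$. These children exist, since $\sigma_{a+1}<K\le\theta H$.

It remains to check that there are enough ports. Fix $\xi$, a node of level $a$, and $v\in V_a$. Consider a path $P$ through $v$ that satisfies the claim above. The indices $j_i$ depend on $P$ but not on its label. Hence, if the $a$-segment of $P$ starting at $v$ is assigned to our node, then $\sigma_{a+1},\dots,\sigma_A$ are determined. At most $K^a$ labels have these coordinates.

By (5), the number of segments that start at $v$ and are assigned to the node is therefore a sum of independent indicators with mean at most $2q_vK^a$. It exceeds $p_a(v)$ with probability at most $2^{-\beta}$. The same holds for segments ending at $v$, and we take a union bound over all nodes and terminals.

In every node, give the assigned segments distinct input and output ports. Consecutive segments meet at the same switch, so every switch has surplus $0$. The $0$-segments are arcs and form matchings in the edge gadgets. This is a routing. □

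### 3.3. Complexity of a Short Flow

*Proof of Theorem 2.* Define the *volume* $\operatorname{vol}(u)=\sum_v\ell_vu_v$. It bounds the cost of every flow. After step 1, the network still carries $(F,L)$, and $\operatorname{vol}(u)\le NFL$.

Consider one iteration, and write $u',F',L'$ for the values set in step 5. By Lemmas 5 and 3, we can sample branches of a fixed routing. By Lemma 4 and Hoeffding's inequality, w.h.p. $|\hat y_v-y_v|\le\eta q_v$ for all $v$. Since $y_v\le q_v$, it follows that
$$Fy_v\le u'_v\le\min\{u_v,\ Fy_v+2\eta u_v\}.$$
Deleted vertices get $u'_v=0$.

Give each walk of Lemma 4 the value $F'/K^A$. The resulting flow has value $F'$, throughputs $Fy_v$, and cost at most $F'L'$. After shortening the walks to paths, we see that the new network carries $(F',L')$. Furthermore,
$$\frac{\operatorname{vol}(u')}{F'L'}\le1+2\eta\kappa_0\,\frac{\operatorname{vol}(u)}{FL}=1+\frac\theta K\cdot\frac{\operatorname{vol}(u)}{FL}.$$
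Since $K^A\ge N$, this ratio is at most $1+2\theta$ after $A$ iterations. At that point the network carries $(F_A,L_A)$, where $F_A=F/\kappa_0^A$ and $L_A=(1+3\theta)^{A^2}L$ in terms of the original $F$ and $L$.

In step 6, let $\nu$ be the power of two in $(\theta F_A/(2N),\theta F_A/N]$, and round the capacities down to multiples of $\nu$. A flow of value $F_A-(N-2)\nu$ survives. Let $F^*$ be $F_A-N\nu$ rounded up to a multiple of $\nu$, and cap the capacities at $F^*$. Then $F^*\ge(1-\theta)F_A$, and a flow of value $F^*$ exists.

Create a row and a column of mass $u_v/\nu$ for each $v\ne s,t$. Add a row $s$ and a column $t$ of mass $F^*/\nu$. Join row $v$ to column $w$ if $(v,w)$ is an arc or $v=w$. The plans of this instance correspond to the flows of value $F^*$, so Theorem 1 finds such a flow. Its cost is at most the volume, which is at most
$$(1+2\theta)F_AL_A\le\frac{(1+2\theta)(1+3\theta)^{A^2}}{1-\theta}\,LF^*\le(1+\gamma)LF^*.$$
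We may take $\kappa=2\kappa_0^A$.

Each iteration evaluates $\widetilde O(K^2)$ branches in parallel, in a tower of size $\widetilde O(NK^3)$. The work is thus $\widetilde O(N^\omega K^{3\omega+2})\le\widetilde O(N^{\omega+\delta})$, and the depth is $\widetilde O(1)$. □

## 4. Complexity of OT Distance

In this section, we turn the rough approximation of Theorem 2 into a high-accuracy algorithm for (1). From now on, $\widetilde O$ hides powers of $\log(n/\varepsilon)$.

We maintain a nonnegative matrix of reduced costs $D_{ij}=C_{ij}-f_i-g_j$. On $\mathcal U(r,c)$, the objectives $\langle C,X\rangle$ and $\langle D,X\rangle$ differ by a constant. Define
$$\operatorname{gap}(D)=\min_{X\in\mathcal U(r,c)}\langle D,X\rangle\ge0.$$

### 4.1. Exhausting the Short Augmenting Paths

A *partial plan* is a matrix $X\ge0$ with $X\mathbf 1\le r$ and $X^T\mathbf 1\le c$. Its *deficit* is $1-\|X\|_1$. Its *residual graph* has the following arcs:

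- $s\to i$, of capacity $r_i-(X\mathbf 1)_i$, for each row $i$;
- $j\to t$, of capacity $c_j-(X^T\mathbf 1)_j$, for each column $j$;
- forward arcs $i\to j$, of infinite capacity and length $D_{ij}$;
- backward arcs $j\to i$, of capacity $X_{ij}$.

All arcs other than the forward ones have length zero. We say that $X$ *admits $(F,\lambda)$* if $F$ units can be sent in this graph along $s$–$t$ paths of length at most $\lambda$.

The following standard rounding step keeps partial plans sparse.

**Lemma 6.** *Let $Z$ be a nonnegative integer $n\times n$ matrix. In $\widetilde O(n^2)$ work and $\widetilde O(1)$ depth, we can find a matrix $B+2Z'$ with the same marginals as $Z$ and with $\langle D,B+2Z'\rangle\le\langle D,Z\rangle$. Here $Z'$ is a nonnegative integer matrix, and $B$ is a $0/1$ matrix with fewer than $2n$ ones. If all marginals are even, then $B=0$.*

*Proof.* The odd entries form a bipartite graph. Root a spanning forest of it. Let $B$ consist of the forest edges below which the sum of the degrees is odd. Removing these edges makes all degrees even, so the remaining edges have an Euler orientation. Add $1$ to the entries directed from rows to columns and subtract $1$ from the other oriented entries, or do the opposite, whichever does not increase the cost. □

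Applying the lemma again to $Z'$, and so on, leaves $O(n\log(2\|Z\|_1))$ nonzero entries.

Put $I=\lceil\log_2(12n^2)\rceil$ and $\gamma=1/I$. The procedure $\mathrm{Augment}(X,F,\lambda)$ converts the residual graph into a network. Each arc of finite positive capacity is subdivided by a vertex of that capacity. The forward arcs are replaced by vertices $(i,\ell)$ of length $\ell$, where
$$\ell=\lambda(1+\gamma)^{-k},\qquad0\le k\le\lceil\log_{1+\gamma}(n/\gamma)\rceil,$$
with arcs $i\to(i,\ell)$, and $(i,\ell)\to j$ whenever $D_{ij}\le\ell$. A path uses at most $n$ forward arcs. So, if $X$ admits $(F,\lambda)$, the network carries $(F,(1+2\gamma)\lambda)$.

The procedure calls Algorithm 1 with these parameters, and fails if that call fails. Otherwise, let $Z$ be the forward part of the returned flow. We sparsify $Z/\nu$ by Lemma 6, and obtain $X'$ from $X$ by adding the sparsified $Z$ and subtracting the backward part. Then $X'$ is a partial plan with $\widetilde O(n)$ new nonzero entries, and
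$$F^*:=\|X'\|_1-\|X\|_1\ge F/\kappa,\qquad\langle D,(X'-X)_+\rangle\le(1+4\gamma)\lambda F^*.\tag{6}$$

The procedure $\mathrm{Exhaust}(X,\rho,\lambda)$ has stages $k=1,\dots,I$. Stage $k$ repeats $\mathrm{Augment}(X,F_k,\lambda_k)$ until it fails, where
$$F_k=2^{-k}\rho,\qquad\lambda_k=(1+5\gamma)^{I-k}\lambda.$$

**Lemma 7.** *Let $X$ have deficit at most $\rho$. W.h.p., $\mathrm{Exhaust}(X,\rho,\lambda)$ makes $O(I\kappa/\gamma)$ augmentations, increases $\langle D,X\rangle$ by at most $e^5\lambda\rho$, and ends with a partial plan that does not admit $(F_I,\lambda)$.*

*Proof.* The last statement holds because the last call fails. The cost bound follows from (6), since $(1+4\gamma)\lambda_k\le\lambda_0\le e^5\lambda$ and the values $F^*$ sum to at most $\rho$.

To count the augmentations, define
$$\Phi_\mu(X)=\max_Y\ \big\{\mu(\|Y\|_1-\|X\|_1)-\langle D,(Y-X)_+\rangle\big\}\ \ge0,$$
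where $Y$ ranges over partial plans. We use two properties of $\Phi$.

First, if $X$ does not admit $(F,\mu)$, then $\Phi_\mu(X)\le\mu F$. Indeed, view $Y-X$ as a difference of $s$–$t$ flows, and decompose it into paths and cycles that agree with it in sign on every arc. The $s$–$t$ paths among them form a flow in the residual graph. Cycles, $t$–$s$ paths, and $s$–$t$ paths longer than $\mu$ contribute nothing positive to the objective. The remaining paths have total value less than $F$.

Second, the inequality $(Y-X)_+\le(Y-X')_++(X'-X)_+$ gives
$$\Phi_\mu(X')\le\Phi_\mu(X)-\mu(\|X'\|_1-\|X\|_1)+\langle D,(X'-X)_+\rangle.\tag{7}$$

At the start of stage $k$ we have $\Phi_{\lambda_{k-1}}(X)\le\lambda_{k-1}F_{k-1}\le7\lambda_kF_k$. For $k=1$ this follows from the bound on the deficit, and for $k>1$ from the first property. By (6) and (7), each augmentation of stage $k$ decreases $\Phi_{\lambda_{k-1}}$ by at least $\gamma\lambda_kF_k/\kappa$. So the stage has at most $7\kappa/\gamma$ augmentations. □

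If much of the deficit survives this procedure, the reduced costs can be improved.

**Lemma 8.** *Suppose that $X$ has deficit greater than $\rho/2$ and does not admit $(F_I,\lambda)$, where $F_I=2^{-I}\rho$. In $\widetilde O(n^\omega)$ work and $\widetilde O(1)$ depth we can w.h.p. find reduced costs $D'$ with $0\le D'_{ij}\le2$ and $\operatorname{gap}(D')\le\operatorname{gap}(D)-\lambda\rho/8$.*

*Proof.* Delete the residual arcs of capacity less than $F_I$. Every remaining $s$–$t$ path has length greater than $\lambda$. Cap the lengths at $\lambda$ and round them down to multiples of $\lambda/n'$, where $n'\in[2n,4n)$ is a power of two. Every $s$–$t$ path still has length at least $\lambda/2$.

Using (F2), let $\pi$ be the distance from $s$, truncated at $\lambda/2$. Put $D'_{ij}=D_{ij}+\pi_i-\pi_j$, which is nonnegative. The gap decreases by
$$\sum_jc_j\pi_j-\sum_ir_i\pi_i=\sum_{i,j}X_{ij}(\pi_j-\pi_i)+\sum_j\big(c_j-(X^T\mathbf 1)_j\big)\pi_j-\sum_i\big(r_i-(X\mathbf 1)_i\big)\pi_i.$$
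We have $\pi_i\le\pi_j$ if the arc $j\to i$ was kept, $\pi_j=\lambda/2$ if $j\to t$ was kept, and $\pi_i=0$ if $s\to i$ was kept. At most $3n^2$ arcs were deleted, each of capacity less than $F_I$. Hence the decrease is at least
$$\tfrac\lambda2\big(\tfrac\rho2-3n^2F_I\big)\ge\lambda\rho/8.$$

Finally, subtract from each column of $D'$ its minimum, and then do the same for the rows. This does not increase the gap. After the first step, $g_j=\min_i(C_{ij}-f_i)$, so any two of the $g_j$ differ by at most $1$. After the second step, every row contains a zero. Therefore all entries are at most $2$. □

### 4.2. The Algorithm and Its Complexity

Let $\psi(\Gamma)=e^5\Gamma\log_2(1/\Gamma)+2\Gamma$. The complete method is listed as Algorithm 2.

---

**Algorithm 2** Approximate OT in Polylogarithmic Depth

**Input:** Accuracy $\varepsilon$.

1. Set $D=C$ and $\Gamma=1$.
2. Set $X=0$ and $\rho=1$.
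3. **While** $\rho>\Gamma$, do steps 4–6:
4. &emsp;Run $\mathrm{Exhaust}(X,\rho,\Gamma/\rho)$.
5. &emsp;If the deficit of $X$ exceeds $\rho/2$, update $D$ by Lemma 8 and go to step 2.
6. &emsp;Set $\rho=\rho/2$.
7. Complete $X$ to $\widehat X\in\mathcal U(r,c)$ by the north-west corner rule.
8. If $\psi(\Gamma)>\varepsilon$, set $\Gamma=\Gamma/2$ and go to step 2.

**Output:** $\widehat X$.

---

**Theorem 3.** *For every fixed $\delta>0$, Algorithm 2 outputs, with probability at least $1-1/n$, a plan $\widehat X\in\mathcal U(r,c)$ that satisfies (2) and has $\widetilde O(n)$ nonzero entries. It takes*
$$\widetilde O(n^{\omega+\delta})\ \text{work}\qquad\text{and}\qquad\widetilde O(1)\ \text{depth}.$$

We first compare this with Table 1. With $\omega\le9/4$, the work exceeds the input size by a factor $\widetilde O(n^{1/4+\delta})$. In return, the depth $1/\varepsilon$ or $\sqrt n$ becomes polylogarithmic. If $\omega=2$, both work and depth are optimal up to the factor $n^\delta$ and logarithms. Without fast matrix multiplication, the proof still gives work $\widetilde O(n^{3+\delta})$.

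*Proof of Theorem 3.* At step 4, the deficit is always at most $\rho$. By Lemma 7, each execution of this step adds at most $e^5\Gamma$ to $\langle D,X\rangle$. When we reach step 7, there have been $\log_2(1/\Gamma)$ such executions since $X$ was reset, and the deficit is at most $\Gamma$. Since the entries of $D$ are at most $2$, we get $\langle D,\widehat X\rangle\le\psi(\Gamma)$. Consequently,
$$\operatorname{gap}(D)\le\psi(\Gamma),\qquad\langle C,\widehat X\rangle-\min_{X\in\mathcal U(r,c)}\langle C,X\rangle=\langle D,\widehat X\rangle-\operatorname{gap}(D)\le\psi(\Gamma).$$
Thus the output satisfies (2).

The parameter $\Gamma$ takes $O(\log(1/\varepsilon))$ values. When a value $\Gamma<1$ is first used, the gap is at most $\psi(2\Gamma)$. By Lemmas 7 and 8, each update in step 5 decreases the gap by at least $\Gamma/8$. So there are $O(\log(1/\Gamma))$ updates for this value.

It remains to bound the size $N$ of the networks. Between two resets of $X$ there are $O(\log(1/\varepsilon)\,I\kappa/\gamma)$ augmentations, and each adds $O(n\log N)$ nonzero entries. As $\kappa$ is polylogarithmic in $N$, all networks fit into $N=n\log_2^k(2n/\varepsilon)$ vertices for a large constant $k=k(\delta)$. We pad them to this size.

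The algorithm therefore makes $\widetilde O(1)$ calls to Algorithm 1 and Lemma 8, each with fresh randomness. A union bound gives the success probability. Step 7 uses prefix sums and adds at most $2n$ nonzero entries. The bounds on work and depth follow from Theorem 2. □

**Corollary 1.** *Let the costs be integers in $[0,W]$, and let the marginals be nonnegative integers of total mass $U$. Then an optimal integer plan can be found, with probability at least $1-1/n$, in $n^{\omega+\delta}\log^{O(1)}(nUW)$ work and $\log^{O(1)}(nUW)$ depth.*

*Proof.* Normalize the data, apply Theorem 3 with $\varepsilon=1/(2UW)$, and scale back. The resulting plan costs at most $1/2$ more than the optimum. Its entries are multiples of $2^{-k}$ for some $k=O(\log(nUW))$. Multiply the plan by $2^k$, and apply Lemma 6 $k$ times with $C$ in place of $D$, each time passing to $Z'$. The marginals are even at every application, so $B=0$. We obtain an integer plan of no greater cost. The optimal value is an integer, so this plan is optimal. □

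The case of unit marginals is the assignment problem. The usual splitting of each vertex into a row and a column extends the corollary to minimum-cost flow with capacities on the vertices.

## 5. Conclusion

We have shown that the OT distance and a sparse transportation plan can be computed to accuracy $\varepsilon$ in depth polylogarithmic in $n/\varepsilon$, with $\widetilde O(n^{\omega+\delta})$ operations. The method compresses nested time-expanded networks into matrices of nearly the original order, and samples their flows to shrink the capacities.

The result is theoretical. The powers of the logarithms grow with $1/\delta$, and we make no claim about practical performance. It remains open whether the factor $n^\delta$ can be removed, and whether polylogarithmic depth is possible with nearly linear work without assuming $\omega=2$.
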